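\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\qq}{\mathbb Q}
\newcommand{\aaa}{\mathbb A}
\newcommand{\pp}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbf T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fC}{\mathfrak C}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

\title{Counting points on log Calabi--Yau fourfolds}
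\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Liu has conjectured that the zero-dimensional Donaldson--Thomas series of a log Calabi--Yau fourfold with simple normal crossing boundary is an explicit power of the MacMahon function. We construct the required orientations and prove the conjecture, as an identity in the Chow groups of the symmetric powers. We also prove Nekrasov's $K$-theoretic formula for every quasi-projective Calabi--Yau fourfold with a volume preserving torus action whose fixed locus is proper.
\end{abstract}

\tableofcontents

\section*{Introduction}

We determine the tautological point counts of an arbitrary log Calabi--Yau fourfold. The answer is the one predicted by Liu \cite[Conjecture~1.12]{Liu1}, extending a conjecture of Cao and Kool \cite{CK} for empty boundary. We obtain it by comparing the virtual class of the Hilbert scheme of points, in any smooth family of fourfolds with a volume form, with that of affine space.

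\paragraph{Summary of main result.}
Let $X$ be a smooth quasi-projective fourfold, $D\subset X$ a simple normal crossing divisor, and $\Omega$ a nowhere vanishing section of $\omega_X(D)$. Let a torus $\TT$, possibly trivial, act on $X$, preserving $D$ and $\Omega$, with $X^\TT$ proper. Let $L$ be an equivariant line bundle. Once it is oriented, the logarithmic Hilbert scheme $\Hilb^n(X|D)$ has an Oh--Thomas virtual class of dimension $n$. We construct a canonical orientation, and prove (Theorem~\ref{thm:main}) that
\begin{equation}\label{eq:main}
\sum_{n\geq0}q^n\int_{[\Hilb^n(X|D)]^\vir}c_n\big((L^{[n]})^\vee\big)
=M(-q)^{\int_Xc_1(L)\,c_3(T_X(-\log D))}\,,
\end{equation}
where $M(q)=\prod_{n>0}(1-q^n)^{-n}$. All classes are equivariant. The mass parameter of \cite{Liu1} is included by letting a factor of $\TT$ act trivially on $X$ and scale $L$.

Formula (\ref{eq:main}) is the degree of an identity between cycle classes on $\Sym^nX$, which has a version for every multiplicative integrand (Theorem~\ref{thm:log}).

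For $D=\varnothing$ we also prove (Theorem~\ref{thm:K}) the refinement
\begin{multline}\label{eq:K}
\sum_{n\geq0}(-q)^n\chi\big(\Hilb^nX,\widehat\OO^\vir\otimes\widehat\Lambda L^{[n]}\big)\\
=\Exp\sum_{j>0}q^j\,\chi\big(X,(T_X-T_X^\vee)(L^{j/2}-L^{-j/2})\big)\,.
\end{multline}
Here $\widehat\Lambda V=\sum_i(-1)^i\bigwedge^iV\otimes(\det V)^{-1/2}$, and $\Exp$ is the plethystic exponential in $q$ and the characters of $\TT$.

\paragraph{Outline.}
In the first part we construct oriented virtual classes for families of fourfolds $X\to S$ which need not be proper. We ask only that $\omega_{X/S}$ be the square of a line bundle on $S$. This class of families is closed under the degenerations we use, while that of Calabi--Yau families is not.

In the second part we show that, after pushforward to the symmetric power, these classes are exponentials of characteristic classes supported on the small diagonals. Passing to the universal family is a device of Pardon \cite{Pardon}. Separating points by double point degenerations, by induction on the number of distinct values, is the method Behrend \cite{Behrend} uses for the homology of families without volume form. We need a version with volume forms and in Chow groups, and prove it in full. Inclusion-exclusion over set partitions was used for such questions by Li \cite{Li} and Rennemo \cite{Rennemo}. The shape of the result is the one Voisin \cite{Voisin} conjectured for universally defined cycles.

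In the third part we insert the known answer for $\aaa^4$. Then we apply the result to the universal expansion of $(X,D)$, which is a Calabi--Yau family.

Formula (\ref{eq:K}) for $\aaa^4$ was conjectured by Nekrasov \cite{Nek} and proved by Kool and Rennemo \cite{KR}. For projective Calabi--Yau fourfolds without boundary, (\ref{eq:main}) is due to Park \cite{Park} when $L$ is the bundle of a smooth connected divisor, and both formulas follow from work of Bojko \cite{Bojko} together with the wall-crossing theorem of \cite{BKLT}. With boundary, the known cases are all of the form $X=\operatorname{Tot}\omega_Y(B)$, for a divisor $B$ in a threefold $Y$. Cao, Zhao and Zhou \cite{CZZ} treat local curves. Liu treats certain local surfaces with normal crossing boundary \cite{Liu1}, and all such $X$ with $B$ smooth \cite{Liu2}. The orientations in these three papers use the presence of $Y$. The results of \cite{Liu2} hold in $K$-theory; we do not treat $K$-theoretic invariants when $D\neq\varnothing$. For threefolds, the analogue of (\ref{eq:main}) is a theorem of Guzman \cite{Guzman}.

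\paragraph{Conventions.}
A \emph{space} is a separated algebraic space of finite type over $\mathbb C$. Chow groups have rational coefficients. Equivariant classes are defined by finite-dimensional approximations to the Borel construction \cite{EG}. Equivariant integrals are defined by localization, so they commute with proper pushforward and are multiplicative on products.

\section{Virtual classes in families}

\subsection{Families and Hilbert schemes}

\begin{defn}
A {\bf family} consists of a smooth morphism of spaces $\pi:X\to S$ of relative dimension $4$, with $S$ normal, a line bundle $\Theta$ on $S$, an isomorphism $\Omega:\pi^\ast\Theta^{2}\to\omega_{X/S}$, and a line bundle $L$ on $X$. It is a {\bf Calabi--Yau family} if $\Theta=\OO_S$.
\end{defn}

We write $X^n_S$ for the fibre power, $\Sym^nX$ for the relative symmetric power, and $\Hilb^nX$ for the relative Hilbert scheme. All three commute with base change. There are proper morphisms
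$$X^n_S\stackrel{\rho}{\longrightarrow}\Sym^nX\stackrel{\nu}{\longleftarrow}\Hilb^nX\,.$$

\begin{rmk}[\'Etale maps]\label{rmk:etale}
Let $u:X'\to X$ be \'etale, and make $X'$ a family by pulling back $\Omega$ and $L$. The cycles on whose support $u$ is injective form an open subspace $(\Sym^nX')^\circ$, which is \'etale over $\Sym^nX$. Its preimage $(\Hilb^nX')^\circ$ is the base change of $\Hilb^nX$ along this \'etale map.

We use this in two ways. For $X'=X\amalg X$, the space $\Hilb^nX'$ is the disjoint union of the $\Hilb^aX\times_S\Hilb^bX$ with $a+b=n$, and the open subspace consists of pairs with disjoint supports.

Secondly, given a subscheme with support $x_1,\ldots,x_k$, let $X'$ be a disjoint union of \'etale neighbourhoods of the $x_i$, with an \'etale map to $\aaa^4\times S$ sending the $x_i$ to distinct points. This identifies $\Hilb^nX$, \'etale locally, with $\Hilb^n\aaa^4\times S$. We call such an identification a {\bf chart}.
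\end{rmk}

\subsection{The obstruction theory}\label{sec:obs}

Let $H=\Hilb^nX$, let $I$ be the universal ideal sheaf, and let $p:H\times_SX\to H$ be the projection. The traceless part $\mathcal G=R\mathcal Hom(I,I)_0$ is a perfect complex supported on the universal subscheme, which is finite over $H$. So Grothendieck duality applies to $\mathcal G$, although $p$ is not proper. Set
$$\EE=Rp_\ast(\mathcal G\otimes\omega_{X/S})[3]\,.$$
The Atiyah class $\mathcal G\to p^\ast\mathbb L_{H/S}[1]$ gives, by duality, a morphism
$$\phi:\EE\longrightarrow\tau^{\geq-1}\mathbb L_{H/S}\,,$$
as in \cite{HT}. The trace pairing on $\mathcal G$ and $\Omega$ give $\EE^\vee[2]\cong\EE\otimes\Theta^{-2}$. So Serre duality defines a nondegenerate symmetric form $\FF^\vee[2]\cong\FF$ on
$$\FF=\EE\otimes\Theta^{-1}\,.$$

These constructions commute with base change, and depend only on an \'etale neighbourhood of the universal subscheme. Hence they are preserved by the maps of Remark~\ref{rmk:etale}. On $\Hilb^aX\times_S\Hilb^bX\subset\Hilb^n(X\amalg X)$ they are the orthogonal sums of those on the factors. The pair $(\EE,\phi)$ does not involve $\Omega$, and is preserved by all charts.

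\begin{lem}\label{lem:local}
The complex $\EE$ has rank $2n$ and amplitude $[-2,0]$, and $\phi$ is an obstruction theory. The intrinsic normal cone $\fC_{H/S}$ is flat over $S$ and commutes with base change. At every closed point of $H$, the fibre of $\fC_{H/S}$ is isotropic for the Serre form.
\end{lem}
\begin{proof}
Let $X_0\subset\pp^5$ be a smooth sextic. For $X_0$ the assertions hold by \cite[Theorem~4.1]{HT} and \cite[Proposition~4.3]{OT}. Given a point of $H$, choose a chart at its support, and a chart at equally many points of $X_0$ with the same images in $\aaa^4$. This identifies $(H,\EE,\phi)$, \'etale locally, with the constant family given by $\Hilb^nX_0$. All claims except the last follow.

For isotropy we may assume that $S$ is a point. The obstruction space at $Z\in H$ is $H^0(X,\mathcal Ext^2(I_Z,I_Z))$, a module of finite length. Replacing $\Omega$ by $f\Omega$ replaces the Serre form $\langle a,b\rangle$ by $\langle fa,b\rangle$. So the form depends only on a finite jet of $\Omega$ along the support of $Z$.

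If $\Omega=f\,dx_1\wedge\ldots\wedge dx_4$ in \'etale coordinates, replace $x_1$ by an $x_1$-primitive of a Taylor polynomial of $f$. In the new coordinates $\Omega$ is standard to any prescribed order. We choose such coordinates on both $X$ and $X_0$. Then the identification above preserves the Serre form at $Z$, as well as the cone.
\end{proof}

\subsection{Orientations}

Locally $\FF$ is a self-dual complex $B\to W\to B^\vee$, where $W$ is a quadratic bundle of even rank. An orientation of $\FF$ selects one of the two families of maximal isotropic subspaces in the fibres of $W$, which are then called positive. Orientations are the sections of an \'etale double cover of $H$, see \cite[Sections~2 and~4]{OT}. An orthogonal sum is oriented so that sums of positive subspaces are positive.

Let $Z\in H$ be a reduced subscheme, and let $K\subset W|_Z$ be the image of $B|_Z$. After trivializing $\Theta$,
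$$K^\perp/K=\bigoplus_{x\in Z}\textstyle\bigwedge^2T_x\,,$$
where $T_x$ is the relative tangent space, and the form on each summand is a multiple of the wedge pairing. For non-zero $v_x\in T_x$, the subspace $\bigoplus_x v_x\wedge T_x$ is maximal isotropic. Its family does not depend on the $v_x$, since they vary in a connected set.

\begin{defn}
An orientation is {\bf canonical} if, for every reduced $Z$, the preimage of $\bigoplus_xv_x\wedge T_x$ in $K^\perp$ is positive.
\end{defn}

\begin{prop}\label{prop:or}
For every family and every $n$ there is a unique canonical orientation. It is compatible with base change, with the maps of Remark~\ref{rmk:etale}, and with the orthogonal sum on $\Hilb^aX\times_S\Hilb^bX$.
\end{prop}
\begin{proof}
The fibres of the proper map $\nu$ are homeomorphic to products of punctual Hilbert schemes. These are connected and simply connected \cite[Lemma~2.2]{KR}. So the orientation cover has exactly two sections over every fibre. By proper base change, it is pulled back from a double cover of $\Sym^nX$.

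The definition prescribes a section of this cover over the dense open subspace of reduced cycles. As $\Sym^nX$ is normal, the section extends uniquely. Each compatibility holds over reduced cycles by definition, and so everywhere.
\end{proof}

From now on all orientations are canonical.

\subsection{The virtual class}

An oriented symmetric complex $\FF$ on a separated Deligne--Mumford stack $H$ has an abelian cone stack $\fC(\FF)$ carrying a quadratic function, with zero locus $\mathfrak Q(\FF)$. There is a Gysin map
$$\sqrt{0^!}:A_\ast\big(\mathfrak Q(\FF)\big)\longrightarrow A_{\ast+\frac12\operatorname{rk}\FF}(H)\,,$$
which commutes with projective pushforward, smooth pullback and Gysin pullback \cite[Section~1 and Appendix~A]{Park}. For external orthogonal sums it satisfies
\begin{equation}\label{eq:whitney}
\sqrt{0^!}(\xi_1\times\xi_2)=\sqrt{0^!}\xi_1\times\sqrt{0^!}\xi_2\,.
\end{equation}
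Indeed, Chow's lemma reduces this to quasi-projective schemes. There the complexes have global self-dual resolutions, and (\ref{eq:whitney}) is the Whitney formula \cite[Lemma~4.8]{KP}.

In our situation $\phi$ embeds $\fC_{H/S}$ in $\fC(\EE)$. A local trivialization of $\Theta$ identifies $\fC(\EE)$ with $\fC(\FF)$. Two such identifications differ by multiplication by a unit, and this preserves every subcone. So the images of $\fC_{H/S}$ glue to a closed subcone
$$\fC^\Theta_{H/S}\subset\fC(\FF)\,.$$
By Lemma~\ref{lem:local}, it is supported on $\mathfrak Q(\FF)$.

\begin{defn}
The {\bf virtual class} of the family is
$$[\Hilb^nX]^\vir=\sqrt{0^!}\,[\fC^\Theta_{H/S}]\in A_{\dim S+n}(\Hilb^nX)\,.$$
\end{defn}

For a Calabi--Yau family, this is Park's square root virtual pullback of $[S]$. Over a point it is the Oh--Thomas class, and for a Borel construction it is the equivariant Oh--Thomas class.

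\begin{prop}\label{prop:vir}
Let $S$ be smooth.
\begin{enumerate}
\item For a morphism $g:S'\to S$ of smooth spaces, $g^![\Hilb^nX]^\vir$ is the virtual class of the pullback family.
\item On the open subspace of disjoint pairs in $\Hilb^aX\times_S\Hilb^bX$, the \'etale pullback of $[\Hilb^{a+b}X]^\vir$ equals
$$\Delta_S^!\big([\Hilb^aX]^\vir\times[\Hilb^bX]^\vir\big)\,.$$
\end{enumerate}
\end{prop}
\begin{proof}
The cones are flat over $S$ and commute with base change. So $g^!$ takes the fundamental class of the cone to that of the cone over $S'$, which proves the first claim.

For the second, charts show that the cone of the fibre product is the fibre product over $S$ of the two cones. This remains true after twisting by $\Theta$. By flatness, its class is $\Delta_S^!$ of the external product. Now apply Proposition~\ref{prop:or} and (\ref{eq:whitney}).
\end{proof}

\begin{ex}\label{ex:one}
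For a Calabi--Yau family, $\Hilb^1X=X$ has obstruction bundle $\bigwedge^2T_{X/S}$. In terms of Chern roots with $x_1+\ldots+x_4=0$, the canonical orientation gives
$$[\Hilb^1X]^\vir=(x_1+x_2)(x_1+x_3)(x_1+x_4)=c_3(T_{X/S})\,.$$
\end{ex}

\section{Point counting theories}

In this section all families have smooth base.

\subsection{Multiplicative and primitive theories}

For $I\subset\{1,\ldots,n\}$ and a class $e_{|I|}$ on $X_S^{|I|}$, let $e_I$ be its pullback to $X^n_S$ along the projection to the factors in $I$. For a decomposition $\{1,\ldots,n\}=I\amalg J$ into non-empty subsets, let $U_{IJ}\subset X^n_S$ be the open subspace where $x_i\neq x_j$ for all $i\in I$ and $j\in J$.

\begin{defn}
A {\bf theory} of degree $n$ assigns to every family a class in $A^\ast(X^n_S)$, invariant under the symmetric group $\Sigma_n$, compatibly with isomorphisms and base change of families. It is {\bf primitive} if it vanishes on every $U_{IJ}$. A sequence of theories $e_n$ of degree $n$ is {\bf multiplicative} if $e_n=e_Ie_J$ on every $U_{IJ}$.
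\end{defn}

By an {\bf integrand} we mean a sequence of classes
$$\Phi_n=\varphi(\EE^\vee)\,\varphi'(L^{[n]})$$
on the Hilbert schemes, where $\varphi$ and $\varphi'$ are the multiplicative characteristic classes of two rational power series, the first with constant term $1$. Since $\rho_\ast$ identifies $A_\ast(X^n_S)^{\Sigma_n}$ with $A_\ast(\Sym^nX)$, there is a unique invariant class $e_n$ with
\begin{equation}\label{eq:en}
\rho_\ast e_n=n!\;\nu_\ast\big(\Phi_n\cap[\Hilb^nX]^\vir\big)\,.
\end{equation}

\begin{prop}\label{prop:mult}
The classes $e_n$ form a multiplicative sequence of theories.
\end{prop}
\begin{proof}
Gysin maps commute with $\rho_\ast$ and $\nu_\ast$, so compatibility with base change follows from the first part of Proposition~\ref{prop:vir}.

For the quotient $\rho$ by a finite group $G$, write $\rho^\ast=|G|\rho_\ast^{-1}$. This takes a subvariety to the sum of the components of its preimage, each weighted by the order of its generic stabilizer \cite[Example~1.7.6]{Fulton}. The stabilizer in $\Sigma_n$ of a point of $U_{IJ}$ lies in $\Sigma_I\times\Sigma_J$. So on $U_{IJ}$ we can compute $\rho^\ast$ by first pulling back along the \'etale map
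$$U_{IJ}/(\Sigma_I\times\Sigma_J)\longrightarrow\Sym^nX\,,$$
and then applying $\rho^\ast$ for $\Sigma_I\times\Sigma_J$. Over this quotient, $\Hilb^nX$ pulls back to the space of disjoint pairs. There $\Phi_n$ becomes $\Phi_{|I|}\Phi_{|J|}$, and the second part of Proposition~\ref{prop:vir} gives $e_n=e_Ie_J$.
\end{proof}

\begin{lem}\label{lem:cum}
Let $(e_n)$ be multiplicative. Define theories $p_n$ recursively by
$$e_n=\sum_\alpha\prod_{B\in\alpha}p_B\,,$$
where $\alpha$ runs over the set partitions of $\{1,\ldots,n\}$. Then every $p_n$ is primitive.
\end{lem}
\begin{proof}
Restrict to $U_{IJ}$. By induction, $p_B$ vanishes there for every proper subset $B$ meeting both $I$ and $J$. The remaining terms give $e_n=p_n+e_Ie_J$.
\end{proof}

\subsection{Linear families}

Let $G\subset GL_4\times\Gm\times\Gm$ be the group of triples $(g,\theta,y)$ with $\theta^2\det g=1$. It is connected and reductive. A principal $G$-bundle on $S$ consists of a vector bundle $V$ of rank $4$, line bundles $\Theta$ and $L$, and an isomorphism $\Theta^2\cong\det V^\vee$. These data make the total space of $V$ a family, which we call {\bf linear}.

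Let $p$ be a theory of degree $n$. On linear families it takes values in $A^\ast(V^{\oplus n})=A^\ast(S)$, so it is a characteristic class of $G$-bundles. By \cite[Theorem~1.3]{Totaro} and \cite[Proposition~6]{EG}, the homogeneous characteristic classes over smooth quasi-projective bases are the homogeneous elements of
$$A^\ast(BG)=\qq[c_1,c_2,c_3,c_4,\ell]\,,\qquad c_i=c_i(V),\quad\ell=c_1(L)\,.$$
Hence there is a unique power series $Q_p\in\qq[[c_1,\ldots,c_4,\ell]]$ which gives the value of $p$ on these linear families. It does so over every smooth space $S$. For $S$ receives a proper, surjective, generically finite map from a smooth quasi-projective scheme, and pullback along this map is injective.

\subsection{Degeneration argument}

A section $\sigma=(\sigma_1,\ldots,\sigma_n)$ of $X^n_S\to S$ has {\bf at least $k$ values} if, for every $s\in S$, at least $k$ of the points $\sigma_i(s)$ are distinct.

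\begin{prop}\label{prop:deg}
Let $p$ be a primitive theory of degree $n$, and let $\sigma$ have at least $k$ values. Assume that $k\geq2$, or that $k=1$ and $Q_p=0$. Then $\sigma^\ast p=0$ in $A^\ast(S)$.
\end{prop}
\begin{proof}
We use descending induction on $k$. For $k>n$ the base is empty.

\paragraph{Step 1. The universal section.}
The section $\sigma$ factors through the open subspace of $X^n_S$ where at least $k$ coordinates are distinct. So $(X,\sigma)$ is a base change of the pullback family over this subspace, with its tautological section, and it suffices to treat that case.

The locus $W\subset S$ of exactly $k$ values is then closed. It is the disjoint union of smooth subspaces $W_\alpha$, indexed by the set partitions with $k$ blocks. The subspace $W_\alpha$ is cut out, scheme-theoretically, by the equations $\sigma_i=\sigma_j$ for $i,j$ in a common block.

\paragraph{Step 2. Degenerating the family.}
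Let
$$b:\widetilde S=\Bl_{W\times0}(S\times\aaa^1)\longrightarrow S\times\aaa^1\,,$$
with exceptional divisor $E=\coprod E_\alpha$. The fibre of $\widetilde S$ over $0\in\aaa^1$ is the divisor $S'+E$, where $S'=\Bl_WS$. (If $k=n$, then $S'$ is empty.) The spaces $\widetilde S$, $S'$ and $E$ are smooth.

Pull back $X$ and $\sigma$ to $\widetilde S$. Over $E_\alpha$, the $\sigma_i$ form $k$ disjoint sections. Let $Z\subset X_E$ be the union of all these. Define
$$\widetilde X=\Bl_Z(X_{\widetilde S})\setminus(\text{strict transform of }X_E)\,.$$
Away from $E$ we have $\widetilde X=X_{\widetilde S}$.

Near a point of $Z$, choose a section $\sigma_i$ through it, relative \'etale coordinates $x_1,\ldots,x_4$ cutting out $\sigma_i$, and an equation $t$ of $E$. Then $Z$ has ideal $(t,x_1,\ldots,x_4)$, and $\widetilde X$ is the chart of the blow-up with relative \'etale coordinates $x_a/t$. From this description we read off three facts.
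\begin{enumerate}
\item The morphism $\widetilde X\to\widetilde S$ is smooth, with relative tangent bundle the pullback of $T_{X/S}$ twisted by $\OO(-E)$. So its relative canonical bundle is the square of $\Theta(2E)$. With the pullback of $L$, it is a family.
\item The restriction $\widetilde X_E$ is an affine bundle over $Z$.
\item Each $\sigma_j$ lifts to a section $\widetilde\sigma_j$ of $\widetilde X$, because $t$ divides $x_a(\sigma_j)$ when $j$ is in the block of $i$.
\end{enumerate}

Let $\xi=\widetilde\sigma^\ast p\in A^\ast(\widetilde S)$. The restrictions of $b_\ast\xi$ to $S\times1$ and to $S\times0$ agree. Therefore
\begin{equation}\label{eq:dp}
\sigma^\ast p=b_\ast(\xi|_{S'})+b_\ast(\xi|_E)\,.
\end{equation}

\paragraph{Step 3. The strict transform.}
We claim that $\widetilde\sigma$ has at least $k+1$ values on $S'$. Off $E$ this is clear. At a point of $S'\cap E_\alpha$, the function $t$ generates the pullback to $S'$ of the ideal of $W_\alpha$. By Step~1, this ideal is also generated by the functions $x_a(\sigma_j)$, taken over all blocks. So one of the quotients $x_a(\sigma_j)/t$ is a unit. But $x_a(\sigma_i)/t=0$ for the chosen section $\sigma_i$ of that block. Hence this block takes at least two values, which proves the claim. By induction, $\xi|_{S'}=0$.

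\paragraph{Step 4. The exceptional divisor.}
If $k\geq2$, then over $E_\alpha$ the section $\widetilde\sigma$ lands in $U_{IJ}$, where $I$ is any block of $\alpha$. As $p$ is primitive, $\xi|_E=0$.

If $k=1$, then $Z=E$, and the section $\widetilde\sigma_1$ makes $\widetilde X_E$ a vector bundle over $E$. The line bundle $L$ on it is pulled back from $Z$. The form $\Omega$ vanishes nowhere, so it is constant along the fibres, which are affine spaces. Thus $\widetilde X_E$ is a linear family, and $\xi|_E=0$ because $Q_p=0$.

So both terms on the right of (\ref{eq:dp}) vanish.
\end{proof}

\subsection{The structure theorem}

For $P\in\qq[[c_1,\ldots,c_4,\ell]]$, write $P(V,L)$ for its value on the Chern classes of $V$ and $L$. Let $\Delta:X\to X^n_S$ be the small diagonal.

\begin{thm}\label{thm:prim}
Every primitive theory is equal to $\Delta_\ast P(T_{X/S},L)$, for a unique power series $P$.
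\end{thm}
\begin{proof}
For any $P$, this formula defines a primitive theory. By the self-intersection formula, its series is $c_4^{n-1}P$. This proves uniqueness.

Let $p$ be primitive. We first show that $c_4^{n-1}$ divides $Q_p$; we may assume $n\geq2$. Take the universal linear family $V$ over an approximation $B$ to $BG$. Let $S$ be the complement of the zero section in $V^{\oplus(n-1)}$, so that
$$A^\ast(S)=A^\ast(B)/(c_4^{n-1})\,.$$
Over $S$ we have the section $\sigma=(v_1,\ldots,v_{n-1},0)$, which has at least two values. By Proposition~\ref{prop:deg}, the class $Q_p=\sigma^\ast p$ vanishes in $A^\ast(S)$. As the approximation is arbitrary, $Q_p=c_4^{n-1}P$ for some $P$.

Now $p'=p-\Delta_\ast P$ is primitive, and $Q_{p'}=0$. Given any family $X\to S$, pull it back to $X^n_S$, and let $\sigma$ be the tautological section. Then $\sigma^\ast p'$ is the value of $p'$ on $X\to S$. It vanishes by Proposition~\ref{prop:deg} with $k=1$.
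\end{proof}

For a set partition $\alpha$, let $\Delta_\alpha:X^\alpha_S\to X^n_S$ be the corresponding diagonal, and $\mathrm{pr}_B:X^\alpha_S\to X$ the projection indexed by the block $B$.

\begin{cor}\label{cor:str}
For every integrand there are power series $P_n$ such that, for all families,
\begin{equation}\label{eq:str}
e_n=\sum_\alpha\Delta_{\alpha\ast}\prod_{B\in\alpha}|B|!\;\mathrm{pr}_B^\ast P_{|B|}(T_{X/S},L)\,.
\end{equation}
\end{cor}
\begin{proof}
By Proposition~\ref{prop:mult}, Lemma~\ref{lem:cum} and Theorem~\ref{thm:prim}, we can write $p_n=n!\,\Delta_\ast P_n$. The diagonals belonging to different blocks meet transversally.
\end{proof}

\begin{cor}\label{cor:exp}
Let $X$ be a smooth quasi-projective fourfold with a nowhere vanishing $\TT$-invariant $4$-form, such that $X^\TT$ is proper. Then, for every equivariant line bundle $L$,
$$\sum_{n\geq0}q^n\int_{[\Hilb^nX]^\vir}\Phi_n=\exp\sum_{n>0}q^n\int_XP_n(T_X,L)\,.$$
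\end{cor}
\begin{proof}
The Borel constructions of $X$ are Calabi--Yau families, so (\ref{eq:str}) holds equivariantly on $X^n$. By (\ref{eq:en}), the coefficient of $q^n$ on the left is $\frac1{n!}\int_{X^n}e_n$. Now apply the exponential formula for set partitions.
\end{proof}

\section{Points on Calabi--Yau fourfolds}

\subsection{Affine space}

We use two integrands:
$$\Phi_n=c_n\big((L^{[n]})^\vee\big)\,,\qquad
\widehat\Phi_n=\sqrt{\td}(\EE^\vee)\,\ch\big(\widehat\Lambda L^{[n]}\big)\,.$$
Denote their series by $P_n$ and $\widehat P_n$. On Calabi--Yau families only the restrictions to $c_1=0$ matter, and we compute these.

The virtual Riemann--Roch theorem \cite[Theorem~6.1]{OT}, applied equivariantly, says
\begin{equation}\label{eq:rr}
\ch\,\chi\big(\Hilb^nX,\widehat\OO^\vir\otimes\widehat\Lambda L^{[n]}\big)
=\int_{[\Hilb^nX]^\vir}\widehat\Phi_n\,.
\end{equation}
No information is lost here, since $\ch$ is injective on rational functions in the square roots of the characters of $\TT$.

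Our only numerical input is the following theorem of Kool and Rennemo \cite[Theorem~1.1]{KR}. For the obstruction theory of Section~\ref{sec:obs} it is \cite[Theorem~1.2]{Liu2}. Let $t_1,\ldots,t_4$ be the characters of the coordinate functions on $\aaa^4$, with $t_1t_2t_3t_4=1$. Let $L=\OO\otimes y^{-1}$, and put $[a]=a^{1/2}-a^{-1/2}$.

\begin{thm}\label{thm:KR}
For some choice of orientations on the $\Hilb^n\aaa^4$, the left hand side of (\ref{eq:K}) is
$$\Exp\frac{[t_1t_2][t_1t_3][t_2t_3][y]}{[t_1][t_2][t_3][t_4]\,[y^{1/2}q][y^{1/2}q^{-1}]}\,.$$
\end{thm}

This expression is the right hand side of (\ref{eq:K}) for $\aaa^4$. Indeed, we have $\prod_i[t_i]=\prod_i(1-t_i)$, and
$$[t_1t_2][t_1t_3][t_2t_3]=\sum_{i=1}^4(t_i^{-1}-t_i)\,,\qquad
\frac{[y]}{[y^{1/2}q][y^{1/2}q^{-1}]}=\sum_{j>0}q^j(y^{-j/2}-y^{j/2})\,.$$

Define elements of $\qq[[c_2,c_3,c_4,\ell]]$ by
$$G_j=\td(V)\,\ch\big((V-V^\vee)(L^{j/2}-L^{-j/2})\big)=j\,c_3\ell+\text{terms of degree}>4\,.$$
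Let $\psi^k$ act on classes of degree $i$ as multiplication by $k^i$.

\begin{prop}\label{prop:P}
After setting $c_1=0$,
$$\widehat P_n=(-1)^n\sum_{jk=n}k^{-5}\psi^kG_j\,,\qquad
P_n=(-1)^n\sum_{jk=n}\frac jk\;c_3\ell\,.$$
\end{prop}
\begin{proof}
Let $R_n$ be the asserted value of $\widehat P_n$, and let $N_n$ be the integral (\ref{eq:rr}) for $\aaa^4$, with the canonical orientation. As $\Hilb^n\aaa^4$ is connected, the orientation of Theorem~\ref{thm:KR} differs from the canonical one by a sign $\epsilon_n$. Integration over $\aaa^4$ is division by $c_4$. So Corollary~\ref{cor:exp} and Theorem~\ref{thm:KR} read
$$\sum_nN_nq^n=\exp\sum_n\frac{\widehat P_n}{c_4}\,q^n\,,\qquad
\sum_n\epsilon_nN_nq^n=\exp\sum_n\frac{R_n}{c_4}\,q^n\,.$$
Multiply the coefficients of $q^n$ by $n!\,c_4^n$ and reduce modulo $c_4$. We get $\epsilon_n\widehat P_1^{\,n}\equiv R_1^n$. Both $R_1$ and, by Example~\ref{ex:one}, $\widehat P_1$ have lowest term $-c_3\ell$. Hence $\epsilon_n=1$ for all $n$, and $\widehat P_n=R_n$.

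The class $\Phi_n$ is the part of $\widehat\Phi_n$ of degree $n$, and there is no part of lower degree. So $P_n$ is the part of $\widehat P_n$ of degree $4$.
\end{proof}

\subsection{Consequences I: empty boundary}

\begin{thm}\label{thm:K}
Let $X$ be a smooth quasi-projective fourfold with a nowhere vanishing $\TT$-invariant $4$-form, such that $X^\TT$ is proper. With the canonical orientations, (\ref{eq:K}) holds for every equivariant line bundle $L$.
\end{thm}
\begin{proof}
Integration over $X$ lowers degrees by $4$, so $\int_Xk^{-5}\psi^kG_j=k^{-1}\psi^k\int_XG_j$. By (\ref{eq:rr}), Corollary~\ref{cor:exp} and Proposition~\ref{prop:P}, the Chern character of the left hand side of (\ref{eq:K}) is
$$\exp\sum_{j,k>0}\frac{q^{jk}}k\,\psi^k\int_XG_j(T_X,L)\,.$$
By Riemann--Roch on $X$, this is the Chern character of the right hand side.
\end{proof}

\subsection{Consequences II: normal crossing boundary}

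Let $(X,D)$, $\Omega$, $\TT$ and $L$ be as in the introduction, with $X$ connected. For the moment we do not require $X^\TT$ to be proper. Put $T^{\log}=T_X(-\log D)$.

\paragraph{Expansions.}
The stack $\Hilb^n(X|D)$ is constructed in \cite{LW} for smooth $D$, and in \cite{MR} in general, where it depends on a polyhedral choice. See \cite{Liu1} for fourfolds. We fix $n$ and any such choice. There is a stack of expansions $\cA$, which we may take to be of finite type, and a universal expansion. Let $\cX\to\cA$ be the open part of the universal expansion obtained by removing the singular and boundary strata of the fibres. It has a contraction $c:\cX\to X$. We use the following features of the construction.
\begin{enumerate}
\item The stack $\cA$ is an Artin fan. It is normal, the identity components of its stabilizers are tori, and it has a dense open point, over which $\cX$ is $X\setminus D$.
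\item The morphism $\cX\to\cA$ is representable, separated and smooth. It is strict, and $\cX\to X\times\cA$ is log \'etale, so $T_{\cX/\cA}=c^\ast T^{\log}$. The torus $\TT$ acts on $\cX$ over $\cA$.
\item The stack $\Hilb^n(X|D)$ is open in the relative Hilbert scheme of $\cX\to\cA$. It is defined by a stability condition which depends only on the support, and which is empty over the open point. It is a Deligne--Mumford stack, and the induced morphism $\bar\nu:\Hilb^n(X|D)\to\Sym^nX$ is proper.
\end{enumerate}

By the second property, $\cX$ becomes a Calabi--Yau family after base change to any normal space. By Proposition~\ref{prop:or} and smooth descent, $\Hilb^n(X|D)$ has a canonical orientation.

The virtual class of \cite{CZZ} and \cite[Proposition~1.9]{Liu1} is the square root virtual pullback of $[\cA]$. The symmetric obstruction theory used there comes from a $(-2)$-shifted symplectic enhancement of the moduli of ideal sheaves. It is given by the Atiyah class and Serre duality (see \cite[Appendix~A]{STV} and \cite[Section~4]{OT}), so it is the one of Section~\ref{sec:obs}. Thus
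$$[\Hilb^n(X|D)]^\vir=\sqrt{0^!}\,[\fC]\,,\qquad\fC=\fC_{\Hilb^n(X|D)/\cA}\,.$$

For positive integers $n_1,\ldots,n_k$ with sum $n$, let $a_{n_1\ldots n_k}:X^k\to\Sym^nX$ be the finite map $(x_i)\mapsto\sum n_ix_i$.

\begin{thm}\label{thm:log}
Let $\Phi$ be any integrand, and $P_n$ its series, evaluated on $(T^{\log},L)$. In $A^\TT_\ast(\Sym^nX)$ we have
$$\bar\nu_\ast\big(\Phi_n\cap[\Hilb^n(X|D)]^\vir\big)
=\sum_{k>0}\frac1{k!}\sum_{n_1+\ldots+n_k=n}(a_{n_1\ldots n_k})_\ast\big(P_{n_1}\times\ldots\times P_{n_k}\big)\,.$$
\end{thm}
\begin{proof}
We write the proof for trivial $\TT$. In general one applies the Borel construction throughout. This replaces $\cA$ by $\cA\times B$, for an approximation $B$ to $B\TT$, and powers of $X$ by fibre powers over $B$; the argument is otherwise the same.

\paragraph{Step 1. Ordering the points.}
Stability depends only on the support, and $\nu$ is proper and surjective. So $\Hilb^n(X|D)$ is the preimage of an open substack $\mathcal S$ of the relative symmetric power of $\cX\to\cA$.

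A torus in the stabilizer of a point of $\mathcal S$ fixes a point in the projective fibre of $\nu$, and must therefore be trivial. So $\mathcal S$ is a Deligne--Mumford stack. It is proper over $\Sym^nX$, because $\Hilb^n(X|D)$ is, and maps properly onto $\mathcal S$.

Let $Y\subset\cX^n_\cA$ be the preimage of $\mathcal S$. It is a Deligne--Mumford stack, smooth over $\cA$ and proper over $X^n$. For a set partition $\alpha$, put $Y_\alpha=\Delta_\alpha^{-1}(Y)$. This is also smooth over $\cA$. So it is reduced, and its part over the open point, which is $(X\setminus D)^\alpha$, is dense. We conclude that
\begin{equation}\label{eq:bir}
Y_\alpha\longrightarrow X^\alpha\quad\text{is proper and birational.}
\end{equation}

\paragraph{Step 2. The formula on $Y$.}
Define $e_n\in A_\ast(Y)$ by (\ref{eq:en}), and consider
$$\zeta=e_n-\sum_\alpha\Delta_{\alpha\ast}\Big(\prod_{B\in\alpha}|B|!\;\mathrm{pr}_B^\ast c^\ast P_{|B|}\cap[Y_\alpha]\Big)\,.$$
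We claim that $\zeta=0$.

For an integral normal Deligne--Mumford stack $S$ over $\cA$, define $\zeta_S\in A_\ast(S\times_\cA Y)$ in the same way, from the fundamental classes of $S\times_\cA\fC$ and $S\times_\cA Y_\alpha$. Choose a projective surjection $f:S\to Y$, generically finite of degree $N$, where $S$ is a smooth connected scheme. For example, resolve the singularities of a finite cover by an integral scheme. Then $\zeta_S=0$, by restricting (\ref{eq:str}) for the family $S\times_\cA\cX$ to an open subspace.

The stacks $\fC$ and $Y_\alpha$ are flat over $\cA$. All other operations in the definition of $\zeta_S$ commute with projective pushforward and smooth pullback. So on $Y\times_\cA Y$, with second projection $\mathrm{pr}_2$, we have
$$0=(f\times\mathrm{id})_\ast\zeta_S=N\,\zeta_Y=N\,\mathrm{pr}_2^\ast\zeta\,.$$
The diagonal is a section of the smooth map $\mathrm{pr}_2$. Gysin pullback along it gives $\zeta=0$.

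\paragraph{Step 3. Contracting the expansions.}
Push the equation $\zeta=0$ forward to $X^n$. By (\ref{eq:bir}) and the projection formula, the image of $e_n$ is
$$\sum_\alpha\Delta_{\alpha\ast}\prod_{B\in\alpha}|B|!\;\mathrm{pr}_B^\ast P_{|B|}\,.$$
Now push forward to $\Sym^nX$ and divide by $n!$. There are $n!/(n_1!\ldots n_k!)$ ordered set partitions with block sizes $n_1,\ldots,n_k$, and every set partition with $k$ blocks has $k!$ orderings. This gives the stated formula.
\end{proof}

\begin{thm}\label{thm:main}
If $X^\TT$ is proper, then (\ref{eq:main}) holds for the canonical orientations. In particular, Conjecture~1.12 of \cite{Liu1} is true.
\end{thm}
\begin{proof}
Take $\Phi_n=c_n((L^{[n]})^\vee)$ in Theorem~\ref{thm:log}, integrate over $\Sym^nX$, and use Proposition~\ref{prop:P}. The left hand side of (\ref{eq:main}) becomes
$$\exp\Big(\sum_{j,k>0}\frac jk\,(-q)^{jk}\int_Xc_1(L)\,c_3(T^{\log})\Big)\,,$$
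and $\sum_{j,k>0}\frac jkq^{jk}=\log M(q)$.

The conjecture is stated under the hypothesis that the fixed loci of all $\Hilb^n(X|D)$ are proper. This implies that $X^\TT$ is proper, because $\Hilb^1(X|D)\to X$ is proper and surjective, and hence surjective on fixed loci.
\end{proof}

\subsection{An example}

Let $X=\pp^4$, and let $D$ be a normal crossing union of smooth hypersurfaces of degrees $d_1,\ldots,d_r$, with $\sum d_i=5$. This pair is projective, so it is not a total space over a threefold. If $h$ is the hyperplane class, then
$$\ch(T^{\log})=5e^h-1-\sum_i(e^{d_ih}-1)\,.$$
As $c_1(T^{\log})=0$, we have $c_3(T^{\log})=2\ch_3(T^{\log})=\frac13(5-\sum_id_i^3)\,h^3$. For $L=\OO(1)$, Theorem~\ref{thm:main} gives
$$\sum_{n\geq0}q^n\int_{[\Hilb^n(\pp^4|D)]^\vir}c_n\big((L^{[n]})^\vee\big)=M(-q)^{(5-\sum_id_i^3)/3}\,.$$
For a smooth quintic the series is $M(-q)^{-40}$. For the five coordinate hyperplanes it is $1$.

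\end{document}
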